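\documentclass[12pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\def\RR{{\mathbb R}}
\def\PP{{\mathbb P}}
\def\Ccal{{\mathcal C}}
\def\Fcal{{\mathcal F}}
\def\Hcal{{\mathcal H}}
\def\Kcal{{\mathcal K}}
\def\Lcal{{\mathcal L}}
\def\Pcal{{\mathcal P}}
\def\Ucal{{\mathcal U}}
\def\Vcal{{\mathcal V}}
\def\gfrak{{\mathfrak g}}
\def\lfrak{{\mathfrak l}}
\def\nfrak{{\mathfrak n}}
\def\G{{\Gamma}}
\def\g{{\gamma}}
\def\La{{\Lambda}}
\def\eps{{\varepsilon}}
\newcommand\GL{\operatorname{GL}}
\newcommand\End{\operatorname{End}}
\newcommand\Lie{\operatorname{Lie}}
\newcommand\pr{\operatorname{pr}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
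\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\begin{document}

\title[Smooth arcs in Anosov limit sets]{On the smooth arcs in the limit set of an Anosov group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\G$ be an Anosov subgroup of a real semisimple Lie group and let $\La$ be its limit set in a self-opposite flag manifold. We prove that the union of the real analytic arcs contained in $\La$ consists of finitely many $\G$-orbits of \textit{special spheres}. These are homogeneously embedded boundaries of rank one symmetric spaces whose stabilizers in $\G$ act as uniform lattices. Every smooth arc in $\La$ lies locally in these spheres along a dense open subset. This extends the finiteness theorems of McMullen, Mohammadi and Oh \cite{MMO} and of Lee and Oh \cite{LO} for convex cocompact groups to arbitrary rank, and from round circles to arbitrary smooth arcs. The proof is topological and uses no classification of measures.
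\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
The limit set of a convex cocompact Kleinian group is in general a fractal, but it may contain round circles. McMullen, Mohammadi and Oh \cite{MMO} proved that, unless the limit set is the whole sphere, these circles form finitely many orbits and each of them is the limit set of a cocompact Fuchsian subgroup. Benoist and Oh \cite{BO} allowed cusps. Lee and Oh \cite{LO} recently treated geometrically finite subgroups of all simple Lie groups of rank one, with boundaries of maximal totally geodesic subspaces in place of circles. Like the theorem of Clozel and Ullmo \cite{CU} on strongly special subvarieties of Shimura varieties, these results say that the homogeneous pieces of a closed set lie in finitely many maximal ones.

We prove a theorem of this kind for Anosov groups in any rank. We do not assume that the pieces are homogeneous: this becomes part of the conclusion.

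\subsection{Anosov groups and special spheres}
Let $G$ be the identity component of the group of real points of a semisimple algebraic group. Let $P\subsetneq G$ be a parabolic subgroup which is conjugate to its opposite, and put $\Fcal=G/P$. Let $\G\subset G$ be a non-elementary $P$-Anosov subgroup in the sense of Labourie \cite{Lab} and Guichard and Wienhard \cite{GW}, with limit set $\La\subset\Fcal$. The main theorem uses only the following two properties.
\begin{itemize}
\item[--] The group $\G$ is word hyperbolic, and the compact set $\La$ is equivariantly homeomorphic to its boundary.
\item[--] Any two distinct points of $\La$ are opposite.
\end{itemize}
By the first property, $\G$ acts properly discontinuously and cocompactly on the space $\La^{(3)}$ of distinct triples \cite{Bow}. We do not assume that $\G$ is Zariski dense.

\begin{definition}
A subset $\Sigma\subset\La$ is a \textit{special sphere} if
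\begin{enumerate}
\item[(i)] it is an orbit $H/P_H$ of a connected simple subgroup $H\subset G$ of real rank one, where $P_H$ is a proper parabolic subgroup of $H$;
\item[(ii)] its stabilizer $\G_\Sigma$ in $\G$ acts cocompactly on $\Sigma^{(3)}$.
\end{enumerate}
\end{definition}

Thus $\Sigma$ is the boundary of a rank one symmetric space. Up to finite index and finite kernel, $\G_\Sigma$ acts on it as a uniform lattice (Proposition \ref{structure}). For example, bend a closed hyperbolic manifold of dimension at least three slightly along a totally geodesic hypersurface. Each lift of the hypersurface gives a special sphere in the limit set of the bent group.

\begin{question}\label{question}
Which smooth arcs does $\La$ contain? Are they all accounted for by finitely many orbits of special spheres?
\end{question}

\subsection{Earlier work}
\subsubsection{Smooth limit sets}
There are many rigidity theorems in which the \textit{whole} limit set is assumed to be a sufficiently smooth manifold. We mention those of Benoist \cite{Ben} for divisible convex sets, of Potrie and Sambarino \cite{PS} for Hitchin representations, of Zimmer \cite{Zim} and Canary, Oh and Zimmer \cite{COZ} under irreducibility or Zariski density assumptions, and of Bogachev \cite{Bog} in pseudo-hyperbolic geometry. See also \cite{ZZ}. In these theorems $\G$ preserves the manifold. In Question \ref{question} the arc has no symmetry to begin with, and the subgroup which preserves it has to be found.

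\subsubsection{Round circles in rank one}
The closest result is that of Lee and Oh \cite{LO}. It rests on the theorems of Ratner \cite{Rat}, Dani and Margulis \cite{DM} and Mozes and Shah \cite{MS} on $\G\backslash G$. They point out that no direct geometric or topological proof is known in their generality, the topological arguments of \cite{MMO} and \cite{BO} being tied to codimension one.

In higher rank there is a further obstacle. The pointwise stabilizer in $G$ of a homogeneous circle is usually not compact. A circle in $\La$ may therefore correspond to an unbounded orbit in $\G\backslash G$, from which one obtains no invariant probability measure. To our knowledge, Question \ref{question} was open in higher rank even for homogeneous circles.

\subsection{Statements of the main results}

\begin{theorem}\label{main}
There are special spheres $\Sigma_1,\dots,\Sigma_r\subset\La$, with $r\geq0$, which have the following properties. Let $Z\subset\La$ be a connected $C^\infty$ submanifold of $\Fcal$ of positive dimension.
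\begin{enumerate}
\item[(1)] Every point of a dense open subset of $Z$ has a neighborhood in $Z$ which is contained in some $\g\Sigma_j$, $\g\in\G$.
\item[(2)] If $Z$ is real analytic, then $Z$ is contained in a single $\g\Sigma_j$.
\end{enumerate}
In particular, the union of the real analytic arcs in $\La$ is $\G\Sigma_1\cup\dots\cup\G\Sigma_r$.
\end{theorem}

So one smooth arc in $\La$, however short, forces $\G$ to contain a uniform rank one lattice, up to finite kernel.

\begin{corollary}\label{cor}\hfill
\begin{enumerate}
\item[(1)] Either $\La$ is itself a special sphere, or the union of the real analytic arcs in $\La$ is meagre in $\La$.
\item[(2)] Let $H\subset G$ be a closed connected non-compact reductive subgroup with compact center, and suppose that $\G\cap H$ is a uniform lattice in $H$. Then a finite index subgroup of $\G\cap H$ is conjugate in $\G$ to a subgroup of one of $\G_{\Sigma_1},\dots,\G_{\Sigma_r}$.
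\end{enumerate}
\end{corollary}

Part (2) applies to the compact totally geodesic submanifolds of dimension at least two in the locally symmetric space of $\G$.

\begin{remark}
If $G$ has rank one, the Anosov subgroups are the convex cocompact ones, and special spheres bound totally geodesic subspaces. We thus obtain a topological proof of the convex cocompact case of the theorem of Lee and Oh on totally geodesic submanifolds of the convex core. Their theorem also allows cusps, which we do not treat.
\end{remark}

\begin{remark}
Every Anosov subgroup is Anosov for some self-opposite $P$, so this condition only specifies which limit set we consider. For a projective Anosov group, $\La$ lies in the manifold of point-hyperplane flags. We make no claim about arcs which become smooth only after projection to projective space.
\end{remark}

\subsection{Strategy of the proof}
We replace unipotent orbits in $\G\backslash G$ by polynomial copies of graded nilpotent groups in the cone over $\La$, which we call \textit{horospheres}. The group $\G$ acts cocompactly on the space of horospheres of a given type, and the distance between two horospheres is measured by polynomials. Pointwise stabilizers never enter. Magnifying a smooth arc produces a horosphere, so the task is to show that finitely many orbits of special spheres contain all horospheres (Theorem \ref{cover}). We do this by descending induction on the dimension, with three ingredients.

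\begin{enumerate}
\item[1.] In a minimal set of horospheres, either the horospheres come from special spheres, or each of them lies in a larger orbit of a Lie group (Proposition \ref{dichotomy}). The proof adapts the polynomial drift on minimal sets that Margulis introduced for the Oppenheim conjecture \cite{Mar89} and that \cite{MMO} applied to circles.
\item[2.] Magnifying such a larger orbit produces a horosphere of larger dimension (Proposition \ref{tangent}). This is a form of nilpotent approximation, in the spirit of \cite{Mit}.
\item[3.] One can magnify while staying away from the special spheres found so far (Lemma \ref{avoid}). This is a variant of the non-divergence argument of Margulis \cite{Mar71} and of the linearization of Dani and Margulis \cite{DM}.
\end{enumerate}

Section \ref{prelim} collects the facts we need on limit sets and special spheres. Section \ref{horo} introduces horospheres, and Section \ref{magnify} deals with magnification. Sections \ref{proofs} and \ref{minimal} contain the proofs of the main results.

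\medskip
\textbf{\textit{Notations}}. The line spanned by a vector $v$ is denoted by $[v]$. For a subset $S$ of a projective space $\PP(E)$, we write $\widehat S\subset E\smallsetminus\{0\}$ for the cone over $S$ and $E_S$ for its linear span. The identity component of a Lie group $A$ is $A^\circ$. We often pass to subsequences without changing notation.

\section{Limit sets and special spheres}\label{prelim}

\subsection{A linear model}
For $x\in\Fcal$, let $\nfrak_x\subset\gfrak$ be the nilradical of the corresponding parabolic subalgebra. Put $E=\bigwedge^{\dim\nfrak_x}\gfrak$, and let $B$ be the $G$-invariant symmetric form on $E$ induced by the Killing form. Taking the top exterior power of $\nfrak_x$ embeds $\Fcal$ equivariantly in $\PP(E)$. The Killing form vanishes on $\nfrak_x$ and pairs $\nfrak_x$ perfectly with $\nfrak_y$ when $x$ and $y$ are opposite. Therefore
\begin{equation}\label{transverse}
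B(v,w)=0\iff[v]=[w]\qquad\text{for }v,w\in\widehat\La.
\end{equation}
For $u\in\widehat\La$ put
$$\La_u=\{v\in\widehat\La: B(u,v)=1\},\qquad d(v,w)=|B(v,w)|.$$
The set $\La_u$ is a copy of $\La\smallsetminus\{[u]\}$, and distances and diameters in it refer to $d$. Multiplication by $t>0$ maps $\La_u$ to $\La_{u/t}$ and multiplies $d$ by $t^2$.

A \textit{frame} is a triple $(u,v,w)$ with $v,w\in\La_u$ and $d(v,w)=1$. The frames form a double cover of $\La^{(3)}$, so $\G$ acts on them properly and cocompactly.

\begin{lemma}\label{basic}\hfill
\begin{enumerate}
\item[(1)] Let $v_i,w_i\in\La_{u_i}$ with $(u_i,v_i)\to(u,v)$. Then $(w_i)$ is bounded in $E$ if and only if $d(v_i,w_i)$ is bounded. If $d(v_i,w_i)\to0$ then $w_i\to v$, and if $d(v_i,w_i)\to\infty$ then $[w_i]\to[u]$.
\item[(2)] There is a constant $C$ such that $d(w,w')\leq C\max(d(v,w),d(v,w'))$ for all $u\in\widehat\La$ and $v,w,w'\in\La_u$.
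\item[(3)] The stabilizer in $\G$ of a vector $u\in\widehat\La$ is finite.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $\|w_i\|\to\infty$, every limit of $w_i/\|w_i\|$ is orthogonal to $u$. By \eqref{transverse} it is a multiple of $u$, and so $d(v_i,w_i)\to\infty$. The assertions follow from this and \eqref{transverse}.

(2) After scaling we may assume $d(v,w')\leq d(v,w)=1$. Move the frame $(u,v,w)$ into a fixed compact set and apply (1).

(3) Otherwise the stabilizer contains an element $\g$ of infinite order. Its second fixed point in $\La$ gives a fixed vector $v\in\La_u$. Then $\g$ preserves $d(v,\cdot)$ on $\La_u$, which contradicts its north-south dynamics.
\end{proof}

\subsection{Special spheres}

\begin{proposition}\label{structure}
Let $S\subset\La$ be a compact connected semialgebraic subset of $\PP(E)$ with more than one point, such that $\G_S$ acts cocompactly on $S^{(3)}$. Then $S$ is a special sphere.

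More precisely, let $A\subset\GL(E_S)$ be the image of the stabilizer of $S$ in $G$. Then $A$ has finitely many components, and $H$ can be chosen to map onto $A^\circ$. The $H$-module $E_S$ is irreducible, and $B$ restricts to its unique invariant bilinear form up to scalars, which is non-degenerate. A finite index subgroup of $\G_S$ maps with finite kernel onto a uniform lattice of $A^\circ$.
\end{proposition}

\begin{proof}
The group $A$ is semialgebraic, so it is closed and has finitely many components. An element of $A$ which fixes $S$ pointwise is a scalar, as $S$ is connected. It is $\pm1$, as it preserves $B$.

The action of $A$ on $S^{(3)}$ is proper. Indeed, suppose that $g_i\in A$ carry a convergent sequence of frames of $S$, with limit $(u,v,w)$, to another convergent sequence. By Lemma \ref{basic}(1), $g_ix$ is bounded for every $x\in\widehat S\smallsetminus\RR u$. These vectors span $E_S$, so $(g_i)$ is bounded. The same holds for $(g_i^{-1})$.

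The preimage of $A^\circ$ in $\G_S$ acts on $S$ as a uniform convergence group \cite{Bow}, hence minimally and strongly proximally. By Furstenberg's description of the boundaries of Lie groups \cite{Fur}, the amenable radical of $A^\circ$ acts trivially, and $S$ is the quotient of $A^\circ$ by a parabolic subgroup. So $A^\circ$ is semisimple and each of its simple factors acts non-trivially. Unless $A^\circ$ is simple of real rank one, a maximal split torus then fixes at least three points of $S$, contradicting properness. We take for $H$ a simple factor of a Levi subgroup of the stabilizer which maps onto $A^\circ$. The assertion on $\G_S$ follows from properness and cocompactness on $S^{(3)}$.

Finally, $E_S$ is generated by a line fixed by $P_H$, so its highest restricted weight space is this line. Hence $E_S$ is irreducible and has only scalar endomorphisms. As $B$ is non-zero on $E_S$, the assertion on $B$ follows.
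\end{proof}

The proposition applies in particular to every special sphere.

\begin{lemma}\label{equation}
One can attach to each special sphere $\Sigma$ a homogeneous polynomial $F_\Sigma\geq0$ on $E$, of positive even degree, so that $F_{\g\Sigma}=F_\Sigma\circ\g^{-1}$ for $\g\in\G$ and the zero set of $F_\Sigma$ in $\widehat\La$ is $\widehat\Sigma$.
\end{lemma}

\begin{proof}
It suffices to construct a $\G_\Sigma$-invariant $F_\Sigma$ for one sphere in each orbit. Take homogeneous generators of positive degree of the algebra of $H$-invariant polynomials on $E_\Sigma$. Form a homogeneous sum of even powers of them and average it over $A/A^\circ$. Let $F_\Sigma$ be its composition with the $B$-orthogonal projection $E\to E_\Sigma$.

By the real Hilbert-Mumford criterion \cite{Bir}, $F_\Sigma(x)=0$ if and only if the projection of $x$ is contracted to $0$ by a non-trivial split one-parameter subgroup $(a_t)$ of $H$. This holds for $x\in\widehat\Sigma$. Conversely, suppose that it holds for $x\in\widehat\La$. The group $(a_t)$ also contracts some $w\in\widehat\Sigma$. By invariance $B(x,w)=0$, and so $[x]=[w]$.
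\end{proof}

By a \textit{finite family} we mean a set $\Kcal$ of special spheres which consists of finitely many $\G$-orbits.

\begin{lemma}\label{locfin}
Let $\Kcal$ be a finite family.
\begin{enumerate}
\item[(1)] For each $\eps>0$, only finitely many members of $\Kcal$ have diameter at least $\eps$ for a fixed Riemannian metric on $\Fcal$.
\item[(2)] Let $(u_i,v_i,w_i)$ be a convergent sequence of frames, and let $\Sigma_i\in\Kcal$ satisfy $F_{\Sigma_i}(v_i)\leq1$ and $F_{\Sigma_i}(w_i)\leq1$. Then $(\Sigma_i)$ takes finitely many values.
\item[(3)] There is an integer $M$ such that, for every frame $(u,v,w)$, at most $M$ members $\Sigma$ of $\Kcal$ satisfy $F_\Sigma(v)\leq1$ and $F_\Sigma(w)\leq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $\g\Sigma$ has diameter at least $\eps$, then by connectedness it contains a triple from a fixed compact subset of $\La^{(3)}$. After modifying $\g$ by an element of $\G_\Sigma$, this triple comes from a fixed compact subset of $\Sigma^{(3)}$. This leaves finitely many choices for $\g$.

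(2) Suppose that the $\Sigma_i$ are distinct. By (1) we may assume that they converge to a point, and by symmetry that this point differs from $\lim[v_i]$. Let $a_i,b_i$ realize the diameter $t_i^{-2}$ of the compact set $\widehat\Sigma_i\cap\La_{v_i}$. Then $t_i\to\infty$, the triple $(v_i/t_i,t_ia_i,t_ib_i)$ is a frame, and
$$|B(t_ia_i,x)|\leq|B(v_i/t_i,x)|\qquad\text{for all }x\in\widehat\Sigma_i.$$
Choose $\g_i\in\G$ which move these frames to a sequence converging to $(v',a,b)$. By (1) we may assume that $\g_i\Sigma_i=\Sigma'$ is constant. Then $|B(a,x)|\leq|B(v',x)|$ on $\widehat\Sigma'$. This fails for $x=v'$, so $F_{\Sigma'}(v')>0$. By homogeneity $F_{\Sigma_i}(v_i)\to\infty$, a contradiction.

(3) This follows from (2) and cocompactness.
\end{proof}

\section{Horospheres}\label{horo}

\subsection{Models and charts}
We identify a simply connected nilpotent Lie group with its Lie algebra, so that polynomials on it make sense.

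\begin{definition}\hfill
\begin{enumerate}
\item[(i)] A \textit{model} $(N,\Phi)$ consists of a simply connected nilpotent Lie group $N$ of positive dimension, a diagonalizable group of automorphisms $(\delta_r)_{r>0}$ with eigenvalues $r^b$, $b>0$, and a polynomial $\Phi$ on $N\times N$. We require that $\Phi$ vanishes exactly on the diagonal and that
$$\Phi(np,nq)=\Phi(p,q),\qquad\Phi(\delta_rp,\delta_rq)=r\,\Phi(p,q).$$
\item[(ii)] A \textit{chart} is a polynomial map $c:N\to E$ with values in some $\La_u$, such that $B(c(p),c(q))=\Phi(p,q)$. Its image $O$ is a \textit{horosphere} of type $(N,\Phi)$ and of dimension $\dim N$, with \textit{center} $u$.
\end{enumerate}
\end{definition}

Put $\Phi_0=\Phi(1,\cdot)$ and $N(R)=\{|\Phi_0|\leq R\}$, a compact connected set. By Lemma \ref{basic}(1), a chart is a closed topological embedding, and
$$S(O)=\{[v]:v\in O\}\cup\{[u]\}$$
is a semialgebraic topological sphere in $\La$. By invariance of domain, an inclusion between two such spheres of the same dimension is an equality.

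As $q\to\infty$ we have $[c(q)]\to[u]$. Pairing with $c(1)$ shows that $c(q)/\Phi_0(q)\to u$. Hence, for the grading of polynomials defined by $\delta_r$,
\begin{equation}\label{top}
c(q)=\Phi_0(q)\,u+(\text{terms of weight}<1).
\end{equation}
In particular, charts of a given type have bounded degree. The \textit{translates} $c(n\,\cdot)$ are again charts of $O$. For $t>0$, the set $tO$ is a horosphere of the same type, with chart $t\,c\circ\delta_{t^{-2}}$ and center $u/t$.

Let $\Hcal$ be the set of horospheres of a fixed type, with the Chabauty topology on closed subsets of $E$. Suppose that $v_i\in O_i$ and that $(u_i,v_i)$ converges, where $u_i$ is the center of $O_i$. By Lemma \ref{basic}(1), charts with $c_i(1)=v_i$ converge along a subsequence to a chart $c$, and then $O_i\to c(N)$. Conversely, if $O_i\to O$ in $\Hcal$, the centers $u_i$ are bounded, since otherwise a limit of $u_i/\|u_i\|$ would be orthogonal to all of $O$. So along a subsequence, suitable charts of $O_i$ converge to a chart of $O$, and the centers converge.

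For $v\in O$, the pair $(u,v)$ extends to a frame, because $O$ is connected and unbounded. Fix a compact set of frames which meets every $\G$-orbit. Let $\Ccal\subset\Hcal$ be the set of horospheres having a point $v$ such that $(u,v)$ extends to a frame in this set. Then $\Ccal$ is compact and meets every $\G$-orbit. Consequently every non-empty closed $\G$-invariant subset of $\Hcal$ contains a minimal one, which we call a \textit{minimal set}.

\begin{lemma}\label{types}
There is a finite list of models such that every special sphere equals $S(O)$ for a horosphere $O$ whose type is in the list.
\end{lemma}

\begin{proof}
Let $N$ be the unipotent radical of $P_H$. Let $u,v\in\widehat\Sigma$ span the lines fixed by $P_H$ and by an opposite parabolic subgroup, with $B(u,v)=1$. Put $c(n)=nv$ and $\Phi(p,q)=B(pv,qv)$. Conjugation by the split torus common to the two parabolic subgroups multiplies $\Phi$ by a character. Since $|\Phi_0|$ is proper, a reparametrization of this action gives the automorphisms $\delta_r$. So $c$ is a chart, and $S(c(N))=\Sigma$ by the Bruhat decomposition.

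By Proposition \ref{structure}, the isomorphism class of the pair $(\Lie H,E_\Sigma)$ determines $\Phi$ up to a scalar, and rescaling $(u,v)$ reduces this scalar to a sign. There are finitely many such pairs with $\dim E_\Sigma\leq\dim E$.
\end{proof}

The next lemma is the source of all drift arguments below.

\begin{lemma}\label{recenter}
Let $f_i$ be polynomial maps of bounded degree from $N$ to a finite dimensional normed space. Suppose that $\max_{N(R_i)}\|f_i\|=\eps$ with $R_i\to\infty$. Along a subsequence, there are $n_i\in N(R_i)$ such that $f_i(n_i\,\cdot)$ converges pointwise to a constant of norm $\eps$.
\end{lemma}

\begin{proof}
We may assume that $f_i\circ\delta_{R_i}$ converges to a polynomial $f$. Choose $q\in N(1)$ with $\|f(q)\|=\eps$ and put $n_i=\delta_{R_i}q$. Then $f_i(n_ip)=f_i\circ\delta_{R_i}(q\,\delta_{R_i}^{-1}p)\to f(q)$.
\end{proof}

\subsection{The foot map}
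Let $\Pcal$ be the space of polynomials on $N$ all of whose terms have weight less than $1$. The group $N$ acts on the affine space $\Phi_0+\Pcal$ by $(n\cdot\varphi)(q)=\varphi(n^{-1}q)$. The group $\RR_{>0}$ acts on it by $r*\varphi=r\,\varphi\circ\delta_r^{-1}$. This action fixes $\Phi_0$ and has positive weights on $\Pcal$.

\begin{lemma}
There is a graded subspace $W\subset\Pcal$ such that
$$N\times W\longrightarrow\Phi_0+\Pcal,\qquad(n,w)\longmapsto n\cdot(\Phi_0+w)$$
is a polynomial bijection with polynomial inverse.
\end{lemma}

\begin{proof}
The map $\Lie N\to\Pcal$, $X\mapsto X\cdot\Phi_0$, is graded. It is injective because $\Phi_0$ vanishes only at $1$. Let $W$ be a graded complement of its image. The map in the statement is then a local diffeomorphism at $(1,0)$. It is equivariant for two contracting actions of $\RR_{>0}$, so it is a global diffeomorphism. The components of its inverse are smooth and homogeneous for positive weights, hence polynomial.
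\end{proof}

Let $c$ be a chart of $O$ and let $x\in\La_u$. By \eqref{top} we can write uniquely
$$B(x,c(\cdot))=\pi_c(x)\cdot(\Phi_0+w_c(x)),\qquad\pi_c(x)\in N,\quad w_c(x)\in W.$$
Both $\pi_c$ and $w_c$ are polynomial in $x$. We call $\pi_c(x)$ the \textit{foot} of $x$, and we set $\pi_c(tx)=\pi_c(x)$ for $t>0$. Translating the chart does not change $w_c$. Multiplying both $O$ and $x$ by $t$ replaces $w_c(x)$ by $t^2*w_c(x)$. Moreover
\begin{equation}\label{foot}
d\big(x,c(\pi_c(x))\big)=|w_c(x)(1)|.
\end{equation}
It follows that $w_c(x)=0$ if and only if $x\in O$. Finally, a subset of $\La_u$ lies at bounded distance from $O$ if and only if $w_c$ is bounded on it. One implication is \eqref{foot}. For the other, if $d(x,c(n))\leq R$, then Lemma \ref{basic}(2) bounds the polynomial $B(x,c(n\,\cdot))$ in terms of $R$.

\subsection{Parallel horospheres}
Let $O,O'\in\Hcal$ have centers $u,u'$. We say that $O'$ is \textit{parallel} to $O$ if $u'=\lambda u$ for some $\lambda>0$ and $O$ lies at bounded distance from $\lambda O'$.

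\begin{lemma}\label{parallel}
Parallelism is an equivalence relation. Fix a chart $c$ of $O$.
\begin{enumerate}
\item[(1)] If $O'$ is parallel to $O$, then $w_c$ is constant on $\lambda O'$. In particular $O$ and $\lambda O'$ are equal or disjoint.
\item[(2)] The map $\pi_c:O'\to N$ is bijective, so there is a unique action of $N$ on $O'$ with $\pi_c(n\cdot x)=n\,\pi_c(x)$. In any chart $c'$ of $O'$ it has the form $n\cdot c'(q)=c'(\alpha(n)q)$, where $\alpha$ is an automorphism of $N$.
\item[(3)] If $x$ and $y$ lie on any two parallels of $O$, then $B(n\cdot x,n\cdot y)=B(x,y)$.
\item[(4)] Replacing $c$ by a chart of any parallel of $O$ composes all these actions with one and the same automorphism of $N$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may rescale so that all centers equal $u$. Put $\alpha=\pi_{c'}\circ c$, and translate $c'$ so that $\alpha(1)=1$. The points $c(p)$ and $c'(\alpha(p))$ stay at bounded distance. So for fixed $a,b\in N$, the polynomial $p\mapsto B(c(pa),c'(\alpha(p)b))$ is bounded, by Lemma \ref{basic}(2). It is therefore constant:
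\begin{equation}\label{diag}
B\big(c(pa),c'(\alpha(p)b)\big)=B\big(c(a),c'(b)\big).
\end{equation}
Viewing both sides as functions of $b$ and taking feet, we find $\alpha(pa)=\alpha(p)\alpha(a)$. The kernel of $\alpha$ is bounded, hence trivial, and so $\alpha$ is an automorphism. It follows that $O'$ lies at bounded distance from $O$. Thus parallelism is symmetric, and it is transitive by Lemma \ref{basic}(2).

Viewing both sides of \eqref{diag} as functions of $a$ gives (1) and (2). Translating $c'$ back only composes $\alpha$ with an inner automorphism.

In (3), both $n\cdot x$ and $n\cdot y$ stay at bounded distance from $c(n)$. So $B(n\cdot x,n\cdot y)$ is a bounded polynomial in $n$, hence a constant. Lastly, (2) and (3) give $\pi_{c'}(n\cdot x)=\alpha(n)\pi_{c'}(x)$ for $x$ on any parallel, which is (4).
\end{proof}

\section{Magnification}\label{magnify}

\subsection{Avoiding a finite family}
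Fix a finite family $\Kcal$, and an integer $e\geq2$ which bounds the degrees of the $F_\Sigma$ for $\Sigma\in\Kcal$. A subset of $\La$ or of $\widehat\La$ is \textit{covered} if it is contained in a single member of $\Kcal$, or in the cone over it.

Let $Q_0$ be a topological space with a family of non-empty open subsets, called \textit{cubes}, arranged in generations $k=0,1,2,\dots$. We assume that $Q_0$ is the only cube of generation $0$, that the cubes of each generation are disjoint and have dense union, and that each cube of generation $k+1$ lies in a cube of generation $k$, its parent. A continuous map $c:Q_0\to\La_u$ is a \textit{patch}, with constants $C>1$, $\theta\in(0,1)$ and $l$, if the following hold for every cube $Q$ of generation $k$ and every $f=F_\Sigma\circ c$ with $\Sigma\in\Kcal$.
\begin{enumerate}
\item[(P1)] The set $c(Q)$ has diameter at most $C\theta^k$ and contains a connected set of diameter greater than $\theta^k/C$.
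\item[(P2)] The supremum of $f$ on the parent of $Q$ is at most $C\sup_Qf$.
\item[(P3)] There is a cube in $Q$, of generation at most $k+l$, on which $f\geq\frac12\sup_Qf$.
\end{enumerate}

\begin{lemma}\label{avoid}
Let $c_i$ be patches with the same constants, whose images are not covered. Along a subsequence, there are $\eta>0$, integers $k_i$ and cubes $Q_i$ of generation $g_i$, with $k_i-g_i\to\infty$, such that for $t_i=(C\theta^{-k_i})^{1/2}$ we have
$$\sup_QF_\Sigma(t_ic_i)\geq\eta$$
for every $\Sigma\in\Kcal$ and every cube $Q\subset Q_i$ of generation $k_i$.
\end{lemma}

\begin{proof}
By Lemma \ref{locfin}(3), for each $i$ the positive numbers $\sup_{Q_0}F_\Sigma\circ c_i$, $\Sigma\in\Kcal$, are bounded away from zero. So we can choose $k_i\geq i$ such that all the functions $f_{\Sigma,i}=F_\Sigma(t_ic_i)$ have supremum at least $1$ on $Q_0$. For the $i$-th patch, define the \textit{height} of a cube of generation $k\leq k_i$ to be $k_i-k$. By (P1), the image under $t_ic_i$ of a cube of height $0$ contains two points at distance $1$. Hence at most $M$ of the $f_{\Sigma,i}$ are bounded by $1$ on such a cube.

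Say that an integer $j\geq0$ is \textit{attained} if, along a subsequence, there are $\eta_j\in(0,1]$ and cubes $Q_i$ of height tending to infinity such that
\begin{enumerate}
\item[(a)] $\sup_{Q_i}f_{\Sigma,i}\geq\eta_j$ for all $\Sigma\in\Kcal$;
\item[(b)] $\eta_j\leq f_{\Sigma,i}\leq1$ everywhere on $Q_i$, for $j$ distinct spheres $\Sigma$ depending on $i$.
\end{enumerate}
Then $0$ is attained and no $j>M$ is. Take the largest attained $j$, with its cubes $Q_i$. We claim that these cubes satisfy the conclusion for large $i$.

If not, then along a subsequence some $f_{\Sigma,i}$ has supremum tending to $0$ on a cube of height $0$ in $Q_i$. Let $Q_i'\subset Q_i$ be a cube of maximal height on which some $f_{\Sigma_i,i}$ has supremum less than $\eta_j$. By (P2) its height tends to infinity, and by (a) it differs from $Q_i$. By maximality and (P2), every $f_{\Sigma,i}$ has supremum at least $\eta_j/C$ on $Q_i'$. The sphere $\Sigma_i$ is not one of those in (b). By (P3) there is a cube $Q_i''\subset Q_i'$, at most $l$ generations later, on which $\eta_j/2C\leq f_{\Sigma_i,i}\leq1$. By (P2) every $f_{\Sigma,i}$ has supremum at least $\eta_j/C^{l+1}$ on $Q_i''$. So $j+1$ is attained, a contradiction.
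\end{proof}

\begin{proposition}\label{avoidhoro}
Let $O_i\in\Hcal$ be horospheres which are not covered. Along a subsequence, there are $t_i\to\infty$ and $\g_i\in\G$ such that $\g_it_iO_i$ converges to a horosphere $O_\infty$, and no horosphere in the closure of $\G O_\infty$ is covered.
\end{proposition}

\begin{proof}
The function $|\Phi|$ is a quasi-metric on $N$ for which Haar measure is doubling. By Christ's theorem \cite[Theorem 11]{Chr}, there are $\theta$, $C$ and a nested system of open cubes in $N$, each generation having full measure, such that a cube of generation $k$ has diameter at most $C\theta^k$ and contains a ball of radius $\theta^k/C$. Let $Q_0$ be a cube of generation $0$.

The restrictions of charts to $Q_0$ are patches with uniform constants. Indeed, the functions $F_\Sigma\circ c$ lie in a finite dimensional space of polynomials which is invariant under translations and under $\delta_r$. So (P2) and (P3) follow from the equivalence of norms and equicontinuity. If $c(N)$ is not covered then neither is $c(Q_0)$, since $F_\Sigma\circ c$ is a polynomial.

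Apply Lemma \ref{avoid} to charts $c_i$ of $O_i$. Let $p_i$ be the center of a ball of radius $\theta^{g_i}/C$ in $Q_i$. Choose $\g_i$ so that $\g_i(u_i/t_i,\,t_ic_i(p_i))$ converges, and let $O_\infty$ be a limit of $\g_it_iO_i$. After scaling by $t_i$, the radii of these balls tend to infinity, while the cubes of generation $k_i$ have diameter at most $C^2$. Hence $O_\infty$ has the following property: for all $v\in O_\infty$ and $\Sigma\in\Kcal$, there is $w\in O_\infty$ with $d(v,w)\leq C^2$ and $F_\Sigma(w)\geq\eta$. This property is closed and $\G$-invariant, and covered horospheres do not have it.
\end{proof}

\begin{proposition}\label{avoidarc}
Suppose that $\La$ contains a $C^\infty$ arc no subarc of which is covered. Then there is a horosphere of dimension one which is not covered.
\end{proposition}

\begin{proof}
We may shrink the arc, so we can parametrize it by a smooth injective map $c:I\to\La_u$. Let $\Vcal$ be the space of functions $F\circ c$, where $F$ is a polynomial of degree at most $e$ on $E$. Let $s$ be the largest integer such that, at some $p\in I$, the functionals $f\mapsto f^{(j)}(p)$ with $j<s$ are linearly independent on $\Vcal$. Near this point all $f\in\Vcal$ satisfy one linear differential equation $f^{(s)}=\sum_{j<s}a_jf^{(j)}$ with smooth coefficients. Shrink $I$ to a small neighborhood of this point.

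Consider $f\in\Vcal$, $p\in I$ and a small $\rho>0$. On any bounded range of $\tau$, the function $\tau\mapsto f(p+\rho\tau)$ differs in $C^1$ norm from its Taylor polynomial of degree less than $s$ by
$$O\big(\rho\,\max_{j<s}\rho^j|f^{(j)}(p)|\big),$$
uniformly in $f$ and $p$. This has two consequences. If $I$ is short enough, (P2) and (P3) hold for its dyadic subintervals. Moreover, any locally bounded sequence of such rescaled functions with $\rho\to0$ converges, along a subsequence, to a polynomial.

For $p\in I$, the function $B(c(p),c(\cdot))$ is a non-zero element of $\Vcal$, so it vanishes at $p$ to a finite order. Shrinking $I$ around a point where this order is minimal, we may assume that it is a constant $\kappa$, and that
$$B(c(p),c(q))=(q-p)^\kappa h(p,q)$$
with $h$ continuous and nowhere zero on $\overline I\times\overline I$. So $c$ is a patch with $\theta=2^{-\kappa}$.

Apply Lemma \ref{avoid} to the constant sequence $c$. Let $p_i$ be the midpoint of $Q_i$ and put $\rho_i=2^{-k_i}|I|$. Choose $\g_i$ so that $\g_i(u/t_i,\,t_ic(p_i))$ converges. By Lemma \ref{basic}(1), the maps $\tau\mapsto\g_it_ic(p_i+\rho_i\tau)$ are locally bounded. They converge along a subsequence to a polynomial map $c_\infty$ on $\RR$ with
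$$B(c_\infty(\tau),c_\infty(\tau'))=a(\tau'-\tau)^\kappa,\qquad a\neq0.$$
This is a chart. Its image is not covered, because $\max_{[0,1]}F_\Sigma\circ c_\infty\geq\eta$ for all $\Sigma\in\Kcal$.
\end{proof}

\subsection{Tangent horospheres}

\begin{definition}\label{extendable}
A horosphere $O$ of type $(N,\Phi)$ is \textit{extendable} if there are a connected Lie group $L$ acting linearly on a finite dimensional space $V$, a vector $x$ whose orbit $Z=Lx$ spans $V$, a linear map $\pr:V\to E$ and a Lie group homomorphism $N\to L$, such that
\begin{enumerate}
\item[(i)] $\pr$ maps $Z$ injectively into $\La_u$, and $n\mapsto\pr(nx)$ is a chart of $O$;
\item[(ii)] $L$ preserves the form $\pr^*B$ up to positive scalars, and $N$ preserves it;
\item[(iii)] $\dim Z>\dim N$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{tangent}
Let $O$ be an extendable horosphere of dimension $m$. If $t_i\to\infty$ and $\g_it_iO\to O_\infty$, then $O_\infty$ is contained in a horosphere of dimension greater than $m$.
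\end{proposition}

\begin{proof}
We first grade $V$. Let $\lfrak\subset\End(V)$ be the image of $\Lie L$. Let $K$ be a small closed ball in a complement of the stabilizer of $x$ in $\lfrak$, so that $X\mapsto\exp(X)x$ is injective on $K$, and put $Z_0=\exp(K)x$. For $y\in Z_0$ write $d(y)=d(\pr x,\pr y)$. This vanishes only at $x$.

For $0\neq\ell\in V^*$, the function
$$M_\ell(r)=\max\{|\ell(y)|:y\in Z_0,\ d(y)\leq r\}$$
is globally subanalytic. It is positive because, by analyticity, every neighborhood of $x$ in $Z_0$ spans $V$. So $M_\ell(r)\sim C_\ell\,r^{a(\ell)}$ as $r\to0$, with $C_\ell>0$ \cite{vdD}. We have $a(\ell)\geq0$, with strict inequality exactly when $\ell(x)=0$. The conditions $a(\ell)\geq a$ define a filtration of $V^*$ by subspaces.

Put $\ell_0=B(u,\pr(\cdot))$, which equals $1$ on $Z$. Complete it by a basis $\ell_1,\dots,\ell_s$ of the annihilator of $x$ which is adapted to the filtration, and write $a_j=a(\ell_j)$. Define $D_r\in\GL(V)$ by $\ell_j\circ D_r=r^{a_j}\ell_j$, so that $D_rx=x$. Put
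$$Z_r(R)=D_r^{-1}\{y\in Z_0:d(y)\leq Rr\}.$$
For fixed $R$ these sets are bounded uniformly in $r$, since $|\ell_j(y)|\leq C\,d(y)^{a_j}$ on $Z_0$ for $j\geq1$.

If $\ell\neq0$ is homogeneous of weight $a$, then $\max_{Z_r(R)}|\ell|\to C_\ell R^a$ as $r\to0$. For a general $\ell\neq0$, the component of lowest weight dominates when $R$ is small. Hence $\liminf_{r\to0}\max_{Z_r(1)}|\ell|>0$, and by compactness this holds uniformly on the unit sphere of $V^*$. We conclude:
\begin{enumerate}
\item[($*$)] a family of linear or bilinear maps on $V$, indexed by small $r$, is bounded as soon as it is uniformly bounded on the sets $Z_r(1)$.
\end{enumerate}

By ($*$) and Lemma \ref{basic}(2), the forms $B_r=r^{-1}D_r^*\pr^*B$ are bounded. Their coefficients are multiples of powers of $r$, so they converge to a form $B_0$ with $D_r^*B_0=rB_0$. Let $Z_\infty$ be the set of limits of sequences $y_i\in D_{r_i}^{-1}Z_0$ with $r_i\to0$. It spans $V$, and
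\begin{equation}\label{proper}
\ell_0(y)=1,\qquad|\ell_j(y)|\leq C\,|B_0(x,y)|^{a_j}\qquad\text{for }y\in Z_\infty,\ j\geq1.
\end{equation}

Next we construct the model. Say that $X\in\End(V)$ has degree $b$ if $D_rXD_r^{-1}=r^bX$. The \textit{leading term} of a non-zero element of $\lfrak$ is its component of largest degree. Let $\nfrak'$ be the span of the leading terms of positive degree. It is a graded Lie algebra of nilpotent endomorphisms. If $X\in\lfrak$ and $Xx\neq0$, then the leading term of $X$ has positive degree, because $\ell_0(Xx)=0$. Therefore $\dim\nfrak'\geq\dim Z>m$.

Let $X=\sum X_b\in\nfrak'$, where $X_b$ is the leading term of $\widetilde X_b\in\lfrak$. Then $X(r)=\sum r^b\widetilde X_b\in\lfrak$ satisfies
$$X(r)\to0,\qquad D_r^{-1}X(r)D_r\to X\qquad\text{as }r\to0.$$
It follows that $N'=\exp\nfrak'$ preserves $Z_\infty$ and $B_0$. Suppose that $n\in N'$ fixes $x$. By \eqref{proper}, each $y\in Z_\infty$ has a bounded orbit under the powers of $n$. As $n$ is unipotent, it fixes $y$, and so $n=1$. Together with \eqref{proper}, this shows that $\Phi'(p,q)=B_0(px,qx)$ vanishes exactly on the diagonal of $N'$. Thus $(N',\Phi')$ is a model, with $\delta_r$ given by conjugation by $D_r$.

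Finally we construct the chart. Choose $n_i\in N$ such that $\g_it_i\pr(n_ix)$ converges to a point of $O_\infty$. Put $r_i=t_i^{-2}$ and
$$T_i=t_i\,\g_i\circ\pr\circ\,n_i\circ D_{r_i}:V\longrightarrow E.$$
Then $T_i^*B=B_{r_i}$, and $T_i$ maps $Z_{r_i}(1)$ into the unit ball of $\La_{\g_iu/t_i}$ around $T_ix$. By Lemma \ref{basic}(1) and ($*$), we may assume that $T_i\to T$. Then $c'(p)=T(px)$ is a chart of type $(N',\Phi')$.

Since $N$ acts freely on $Nx$, the leading terms of the elements of $\Lie N$ span an $m$-dimensional subspace $\nfrak''\subset\nfrak'$. For $X\in\nfrak''$ we can take $X(r)\in\Lie N$, and so $c'(\exp\nfrak'')\subset O_\infty$. A proper continuous injection of $\RR^m$ into itself is surjective. Hence $O_\infty\subset c'(N')$.
\end{proof}

\section{Proof of the main results}\label{proofs}

Theorem \ref{main} will follow from the next statement.

\begin{theorem}\label{cover}
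There is a finite family which covers every horosphere of every type.
\end{theorem}

We need the following description of minimal sets, whose proof occupies Section \ref{minimal}.

\begin{proposition}\label{dichotomy}
Let $Y\subset\Hcal$ be a minimal set. Either $S(O)$ is special for every $O\in Y$, or every $O\in Y$ is extendable.
\end{proposition}

\subsection{Proof of Theorem \ref{cover}}
There are no horospheres of dimension greater than $\dim\Fcal$. By descending induction, assume that a finite family $\Kcal$ covers all horospheres of dimension greater than $m$. The word ``covered'' refers to $\Kcal$. We show that the spheres $S(O)$, for $O$ of dimension $m$ and not covered, are special and form finitely many orbits. Adding them to $\Kcal$ then completes the induction. In the three steps below, horospheres have dimension $m$ unless stated otherwise.

\medskip
\textbf{Step 1. If a minimal set $Y$ contains a horosphere $O$ which is not covered, then the spheres of $Y$ are special.}
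\medskip

Otherwise $O$ is extendable, by Proposition \ref{dichotomy}. Proposition \ref{avoidhoro}, applied to the constant sequence $O$, gives a limit $O_\infty$ of $\g_it_iO$, with $t_i\to\infty$, which is not covered. By Proposition \ref{tangent}, $O_\infty$ lies in a horosphere of dimension greater than $m$. So it is covered, a contradiction.

\medskip
\textbf{Step 2. If $O_i\to O$ and $\Sigma=S(O)$ is special and not covered, then $S(O_i)=\Sigma$ for large $i$.}
\medskip

Suppose that $S(O_i)\neq\Sigma$ along a subsequence, and choose charts $c_i$ converging to a chart of $O$. The polynomials $F_\Sigma\circ c_i$ are non-zero and tend to $0$. For $0<\eps<1$, let $\Hcal_\eps\subset\Hcal$ be the set of horospheres on which some $F_{\g\Sigma}$, $\g\in\G$, is identically equal to $\eps$. This set is $\G$-invariant, and it is closed by Lemma \ref{locfin}(2).

It is also non-empty. Choose $t_i\to\infty$ with $\max_{N(1)}F_\Sigma(t_ic_i)=\eps$. By Lemma \ref{recenter} with $R_i=t_i^2$, there are charts $c_i'$ of $t_iO_i$ such that $F_\Sigma\circ c_i'\to\eps$ pointwise. Choose $\g_i$ so that $\g_ic_i'$ converges. By Lemma \ref{locfin}(2) we may assume that $\g_i\Sigma$ is constant, and then the limit belongs to $\Hcal_\eps$.

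For small $\eps$, no member of $\Hcal_\eps$ is covered. Otherwise there are $\eps_j\to0$ and a convergent sequence $O_j'\to O'$ with $S(O_j')\subset\Sigma_j\in\Kcal$ and $F_{\g_j\Sigma}=\eps_j$ on $O_j'$. By Lemma \ref{locfin}(2) we may assume that $\Sigma_j$ and $\g_j\Sigma$ are constant. Then $S(O')$ lies in both. It equals $\g_j\Sigma$ for reasons of dimension, so $\Sigma$ is covered, contrary to our assumption.

Fix such an $\eps$ and apply Step 1 to a minimal subset of $\Hcal_\eps$. We obtain a horosphere $O'$, with center $u'$, such that $\Sigma'=S(O')$ is special and $F_\Sigma=\eps$ on $O'$. By homogeneity,
$$F_\Sigma=\eps\,B(u',\cdot)^{\deg F_\Sigma}\qquad\text{on }\widehat\Sigma'.$$
So every element of $\G_\Sigma\cap\G_{\Sigma'}$ maps $u'$ to $\pm u'$, and this group is finite by Lemma \ref{basic}(3).

On the other hand, take frames $(u',v_j,w_j)$ with $v_j,w_j\in O'$ and $v_j\to\infty$. Along a subsequence, there are distinct $\g_j\in\G_{\Sigma'}$ which move them to a convergent sequence. By Lemma \ref{locfin}(2), the spheres $\g_j\Sigma$ take finitely many values. So $\G_\Sigma\cap\G_{\Sigma'}$ is infinite, a contradiction.

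\medskip
\textbf{Step 3. Conclusion.}
\medskip

Let $(O_i)$ be a sequence of horospheres of one type, none of which is covered. We claim that infinitely many of the $S(O_i)$ are $\G$-translates of one special sphere.

Take $t_i$ and $O_\infty$ as in Proposition \ref{avoidhoro}, and let $O$ belong to a minimal subset of the closure of $\G O_\infty$. Then $S(O)$ is not covered, and it is special by Step 1. By a diagonal argument, suitable $\G$-translates of a subsequence of $(t_iO_i)$ converge to $O$. The claim now follows from Step 2.

Applied to a constant sequence, the claim shows that $S(O)$ is special whenever $O$ is not covered. Combined with Lemma \ref{types}, it shows that the special spheres of dimension $m$ which are not covered form finitely many orbits. \qed

\subsection{Proof of Theorem \ref{main}}
Let $\Kcal$ be given by Theorem \ref{cover}, and let $\Sigma_1,\dots,\Sigma_r$ represent its orbits. By Proposition \ref{avoidarc}, every smooth arc in $\La$ has a covered subarc.

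If (1) fails, there is a coordinate box in $Z$ in which each of the countably many closed sets $Z\cap\Sigma$, $\Sigma\in\Kcal$, is nowhere dense. By the Kuratowski-Ulam theorem, some coordinate segment of this box meets each of them in a nowhere dense subset of the segment. This segment has no covered subarc, a contradiction.

If $Z$ is real analytic, then by (1) some $F_\Sigma$ vanishes on the cone over a non-empty open subset of $Z$. So it vanishes on $\widehat Z$, and $Z\subset\Sigma$ by Lemma \ref{equation}. The last assertion follows, since a special sphere is a union of real analytic arcs. \qed

\subsection{Proof of Corollary \ref{cor}}
(1) Suppose that the union is not meagre. Then some special sphere $\Sigma$ has an interior point $z$ in $\La$. As $z$ is a limit point of $\G_\Sigma$, a sequence in $\G_\Sigma$ converges to the constant map $z$ on the complement of one point of $\La$. So this complement lies in $\Sigma$, and $\Sigma=\La$.

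(2) The group $\Delta=\G\cap H$ is undistorted in $G$, hence in $\G$. So it is word hyperbolic, and $H$ has real rank one. Let $\g\in\Delta$ have infinite order. Since $\G$ is Anosov, $\g$ has a unique attracting fixed point $x$ in $\Fcal$, and $x\in\La$ \cite{GW}.

The elements $h\in H$ for which $(\g^{-n}h\g^n)_{n\geq0}$ is bounded form a minimal parabolic subgroup $P_H$ of $H$. If $h\in P_H$ is close to $1$, so are all these conjugates. Then $hx=\g^n(\g^{-n}h\g^n)x\to x$, and so $hx=x$. The center of $H$ fixes $x$ by uniqueness, and in rank one it generates $P_H$ together with $P_H^\circ$. Thus $P_H$ fixes $x$.

As $\Delta$ acts minimally on $H/P_H$, the orbit $Hx$ is contained in $\La$. It is not a point, because $\Delta$ is not elementary. By Theorem \ref{main} it lies in a member of $\Kcal$, and by Lemma \ref{locfin}(1) it lies in only finitely many. These are permuted by $\Delta$. \qed

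\section{Proof of Proposition \ref{dichotomy}}\label{minimal}

Let $Y\subset\Hcal$ be a minimal set. We first show that, unless the spheres of $Y$ are special, each horosphere of $Y$ has arbitrarily close parallels in $Y$ which lie on other spheres. We then show that the union of its parallels in $Y$ is an orbit of a Lie group.

Let $k$ be the degree of the polynomial projection $\Phi_0+\Pcal\to W$. Give $\RR\times W$ the maximum of the absolute value and a norm on $W$. For two charts $c,c'$ with centers $u,u'$, put
$$\lambda(p)=B(c(p),u'),\qquad\Psi_{c,c'}(p)=\Big(\lambda(p)-1,\ \lambda(p)^k\,w_{c'}\big(c(p)/\lambda(p)\big)\Big).$$
This is a polynomial map $N\to\RR\times W$ of bounded degree. It depends continuously and $\G$-invariantly on $(c,c')$, and it does not change when $c'$ is translated.

Suppose that $\Psi_{c,c'}$ is a constant $\xi=(\lambda-1,w)$ with $\|\xi\|<\frac12$. Then \eqref{top} gives $B(u,u')=0$, so $u'=\lambda u$. By \eqref{foot}, $O'=c'(N)$ is parallel to $O=c(N)$. Moreover $w=0$ if and only if $O=\lambda O'$. When $O$ and $O'$ belong to $Y$, we call $\xi$ a \textit{displacement} of $O$.

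\begin{lemma}\label{limit}
Let $c_i,c_i'$ be charts of members of $Y$ such that $\Psi_{c_i,c_i'}$ converges pointwise to a constant $\xi$ with $\|\xi\|<\frac12$. Then $\xi$ is a displacement of every $O\in Y$.
\end{lemma}

\begin{proof}
Using $\G$ we may assume that $c_i\to c$. The centers $u_i'$ have bounded pairing with each $c_i(p)$, so they are bounded by \eqref{transverse}. Translate $c_i'$ so that the foot of $c_i(1)$ is $1$. By \eqref{foot} and Lemma \ref{basic}(1), the points $c_i'(1)$ are bounded. So we may assume that $c_i'\to c'$, and then $\Psi_{c,c'}=\xi$.

The same argument shows that the set of $O\in Y$ having $\xi$ as a displacement is closed. This set is non-empty and invariant, so it equals $Y$.
\end{proof}

We may therefore speak of the displacements of $Y$.

\begin{lemma}\label{drift}
Either $S(O)$ is special for every $O\in Y$, or $Y$ has arbitrarily small displacements $(\lambda-1,w)$ with $w\neq0$.
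\end{lemma}

\begin{proof}
Assume that the second alternative fails. We first prove that $tY=Y$ for all $t>0$.

The set $Y$ has no isolated point. Otherwise it is a single discrete orbit $\G O$, and $Y\cap\Ccal$ is finite. The stabilizer of $O$ then acts cocompactly on $O$, so it is infinite. It fixes the center of $O$, which contradicts Lemma \ref{basic}(3).

So there are charts $c_i'\to c$ of members of $Y$ with $c_i'(N)\neq c(N)$. The polynomials $\Psi_i=\Psi_{c,c_i'}$ are non-zero and tend to $0$. If infinitely many of them are constant, they are themselves displacements. If not, for each small $\eps>0$ there are $R_i\to\infty$ with $\max_{N(R_i)}\|\Psi_i\|=\eps$, and Lemmas \ref{recenter} and \ref{limit} give a displacement of norm $\eps$. In both cases $Y$ has arbitrarily small non-zero displacements. By our assumption, the small ones have the form $(\lambda-1,0)$. For each of them the minimal sets $\lambda Y$ and $Y$ meet, so they are equal. The closed subgroup $\{t>0:tY=Y\}$ is thus not discrete, and it is all of $\RR_{>0}$.

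Next we prove that $O\mapsto S(O)$ is locally constant on $Y$. Otherwise we can choose $c_i'\to c$ as above with $S(c_i'(N))\neq S(c(N))$. Write $\Psi_i=(\lambda_i-1,\omega_i)$. Then $\omega_i\neq0$, since $\omega_i=0$ would give $S(c(N))\subset S(c_i'(N))$. Multiplying both horospheres by $t$ keeps them in $Y$ and replaces $\Psi_i$ by
$$(\lambda_i-1,\ t^2*\omega_i)\circ\delta_{t^{-2}}.$$
The action $*$ has positive weights on $W$. So for each small $\eps>0$ there are $t_i\to\infty$ with $\max_{N(1)}\|t_i^2*\omega_i\|=\eps$. Meanwhile $\lambda_i\to1$ uniformly on $N(1)$. Lemmas \ref{recenter} and \ref{limit}, with $R_i=t_i^2$, give a displacement $(0,w)$ with $\|w\|=\eps$. This contradicts our assumption.

Thus $S(\cdot)$ takes finitely many values on $Y\cap\Ccal$. Fix $O\in Y$ with center $u$, and put $S=S(O)$. For distinct $v,w\in O$, choose $t>0$ so that $(u/t,tv,tw)$ is a frame. An element of $\G$ which moves this frame into our fixed compact set moves $tO$ into $Y\cap\Ccal$. So it moves $S$ to one of finitely many spheres. It follows that all these frames can be moved into one compact set by elements of $\G_S$.

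Now take three distinct points $v,w,z\in O$, ordered so that $d(v,w)$ is the smallest of the three distances. Normalize the frame $(u/t,tv,tw)$ by $\G_S$ as above. The point $tz$ is at distance at least $1$ from both $tv$ and $tw$. So the image of the triple $([v],[w],[z])$ lies in a fixed compact subset of $S^{(3)}$. Hence $\G_S$ acts cocompactly on $S^{(3)}$, and $S$ is special by Proposition \ref{structure}.
\end{proof}

From now on we assume the second alternative of Lemma \ref{drift}. Fix $O\in Y$, with chart $c$ and center $u$, and put $\beta=B(u,\cdot)$. Call the members of $Y$ which are parallel to $O$ the \textit{leaves}, and let $\widetilde Z\subset\{\beta>0\}$ be their union. By Lemma \ref{parallel}, the leaves are pairwise disjoint, and $N$ acts on $\widetilde Z$ preserving $B$, $\beta$ and each leaf.

The set $\widetilde Z$ is closed in $\{\beta>0\}$. Indeed, let $y_j\to y$ with $y_j\in\widetilde Z$ and $\beta(y)>0$. Along a subsequence, the leaves through $y_j$ converge to a member of $Y$ through $y$. The function $z\mapsto w_c(z/\beta(z))$ is constant on it, so it is a leaf. Moreover, for $n\in N$ the points $n\cdot y_j$ are bounded, and any limit of them is the point of this leaf with foot $n\pi_c(y)$. So each $n\in N$ acts continuously on $\widetilde Z$.

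Let $\Ucal$ be the space of continuous functions on $\widetilde Z$ spanned by the functions $y\mapsto\ell(n\cdot y)$, for $\ell\in E^*$ and $n\in N$. It is finite dimensional, because by Lemma \ref{parallel}(2) the maps $n\mapsto n\cdot y$ are polynomials of bounded degree. Let $\Lcal$ be the semigroup of maps $\iota:\widetilde Z\to\widetilde Z$ which preserve $B$, multiply $\beta$ by a positive constant, and satisfy $\iota^*\Ucal\subset\Ucal$. Its elements are continuous, and it contains the transformations by $N$.

\begin{lemma}\label{group}
The semigroup $\Lcal$ is a group, and it acts transitively on $\widetilde Z$.
\end{lemma}

\begin{proof}
Let $y_1,y_2\in\widetilde Z$ lie on leaves $O_1,O_2$ with centers $u_1,u_2$. Fix a chart $c_1$ of $O_1$, and let $N$ act through this chart. By Lemma \ref{parallel}(4), this does not change the set of transformations by $N$. By minimality there are $\g_i\in\G$ and $n_i\in N$ with $\g_iO_1\to O_2$ and $\g_i(n_i\cdot y_1)\to y_2$. The maps $\iota_i(y)=\g_i(n_i\cdot y)$ belong to $\Ucal\otimes E$, preserve $B$, and satisfy $B(\g_iu_1,\iota_iy)=B(u_1,y)$. By Lemma \ref{basic}(1) they are pointwise bounded. So we may assume that they converge to some $\iota\in\Ucal\otimes E$.

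The map $\iota$ preserves $B$, sends $y_1$ to $y_2$, and satisfies $B(u_2,\iota y)=B(u_1,y)$. The composition $c_2=\iota\circ c_1$ is a chart of $O_2$. For any leaf $O'$, a subsequence of $(\g_iO')$ converges to a member of $Y$ containing $\iota(O')$. This limit is parallel to $O_2$, because the constancy in Lemma \ref{parallel}(1) passes to the limit. So $\iota$ maps each leaf into a leaf.

Since $\pi_{c_2}\circ\iota=\pi_{c_1}$, the map $\iota$ intertwines the actions of $N$ defined by $c_1$ and by $c_2$. By Lemma \ref{parallel}(4), for each $n\in N$ there is therefore $n'\in N$ with $n\circ\iota=\iota\circ n'$. As $\iota\in\Ucal\otimes E$ and $\Ucal$ is $N$-invariant, we get $\iota^*\Ucal\subset\Ucal$. Thus $\iota\in\Lcal$, and $\Lcal$ is transitive.

Next suppose that $\iota\in\Lcal$ fixes a point $y_0$. Then it preserves $\beta$, and it maps each of the compact sets
$$K_R=\{y\in\widetilde Z:R^{-1}\leq\beta(y)\leq R,\ |B(y_0,y)|\leq R\}$$
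into itself. For $y\in K_R$, choose $k_1<k_2<\cdots$ so that $\iota^{k_j}y$ converges. Then $B(y,\iota^{k_{j+1}-k_j}y)\to0$, and so $\iota^{k_{j+1}-k_j}y\to y$. Hence $y\in\iota(K_R)$, and $\iota$ is surjective.

For a general $\iota\in\Lcal$, transitivity gives $\iota'\in\Lcal$ such that $\iota\iota'$ has a fixed point. So $\iota$ is surjective. Then $\iota^*$ is injective on $\Ucal$, hence bijective. Since $\Ucal$ separates points, $\iota$ is bijective, and its inverse lies in $\Lcal$.
\end{proof}

We can now verify Definition \ref{extendable}. Evaluation gives a continuous map $\mathrm{ev}:\widetilde Z\to\Ucal^*$. Restriction to linear functions gives a linear map $\pr:\Ucal^*\to E$ with $\pr\circ\,\mathrm{ev}=\mathrm{id}$. So $\mathrm{ev}$ is a homeomorphism onto a closed subset of $\{\beta\circ\pr>0\}$, and its image spans $\Ucal^*$. This identifies $\Lcal$ with the closed subgroup of $\GL(\Ucal^*)$ which preserves $\mathrm{ev}(\widetilde Z)$ and $\pr^*B$ and multiplies $\beta\circ\pr$ by a positive character $\chi$. Thus $\Lcal$ is a Lie group. It acts transitively on the locally compact space $\widetilde Z$, so its orbit maps are open.

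Let $L=\Lcal^\circ$, and let $g\in L$ act on $\Ucal^*$ by $\chi(g)^{-1}g$. Put $x=\mathrm{ev}(c(1))$ and $Z=Lx$, and let $V$ be the span of $Z$. The points of $Z$ have the form $\mathrm{ev}(y)/\beta(y)$, so $\pr(Z)\subset\La_u$. If two points $y$ and $ty$ of $\widetilde Z$ are proportional, then so are their leaves, by Lemma \ref{parallel}(1). In that case $n\cdot ty=t(n\cdot y)$ for all $n$, and so $\mathrm{ev}(ty)=t\,\mathrm{ev}(y)$. Hence $\pr$ is injective on $Z$. The action of $N$ gives a homomorphism $N\to L$, and conditions (i) and (ii) hold.

It remains to check (iii). Take displacements $(\lambda_j-1,w_j)\to0$ of $O$ with $w_j\neq0$. By \eqref{foot} and Lemma \ref{basic}(1), the corresponding leaves contain points $y_j\to c(1)$. By Lemma \ref{parallel}(1), $[y_j]\notin S(O)$. As orbit maps are open, $y_j=g_jc(1)$ with $g_j\to1$ in $\Lcal$. If $\dim Z=\dim N$, the product of $N$ and the stabilizer of $x$ contains a neighborhood of $1$ in $L$. This gives $[y_j]\in S(O)$ for large $j$, which is false. So $\dim Z>\dim N$, and $O$ is extendable. This proves Proposition \ref{dichotomy}. \qed

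\begin{thebibliography}{MMO17}

\bibitem[Ben04]{Ben} Y. Benoist, \textit{Convexes divisibles I}, in Algebraic groups and arithmetic, Tata Inst. Fund. Res., 2004, 339--374.

\bibitem[BO22]{BO} Y. Benoist and H. Oh, \textit{Geodesic planes in geometrically finite acylindrical $3$-manifolds}, Ergodic Theory Dynam. Systems 42 (2022), 514--553.

\bibitem[Bir71]{Bir} D. Birkes, \textit{Orbits of linear algebraic groups}, Ann. of Math. 93 (1971), 459--475.

\bibitem[Bog26]{Bog} N. Bogachev, \textit{$C^1$-rigidity of $\mathbb H^{p,q}$-convex cocompact representations of Gromov hyperbolic groups}, arXiv:2611.03539.

\bibitem[Bow99]{Bow} B. Bowditch, \textit{Convergence groups and configuration spaces}, in Geometric group theory down under, de Gruyter, 1999, 23--54.

\bibitem[COZ24]{COZ} R. Canary, H. Oh and A. Zimmer, \textit{Bi-Lipschitz rigidity of discrete subgroups}, arXiv:2405.00249.

\bibitem[Chr90]{Chr} M. Christ, \textit{A $T(b)$ theorem with remarks on analytic capacity and the Cauchy integral}, Colloq. Math. 60/61 (1990), 601--628.

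\bibitem[CU05]{CU} L. Clozel and E. Ullmo, \textit{\'Equidistribution de sous-vari\'et\'es sp\'eciales}, Ann. of Math. 161 (2005), 1571--1588.

\bibitem[DM93]{DM} S. G. Dani and G. A. Margulis, \textit{Limit distributions of orbits of unipotent flows and values of quadratic forms}, Adv. Soviet Math. 16 (1993), 91--137.

\bibitem[vdD86]{vdD} L. van den Dries, \textit{A generalization of the Tarski-Seidenberg theorem, and some nondefinability results}, Bull. Amer. Math. Soc. 15 (1986), 189--193.

\bibitem[Fur63]{Fur} H. Furstenberg, \textit{A Poisson formula for semi-simple Lie groups}, Ann. of Math. 77 (1963), 335--386.

\bibitem[GW12]{GW} O. Guichard and A. Wienhard, \textit{Anosov representations: domains of discontinuity and applications}, Invent. Math. 190 (2012), 357--438.

\bibitem[Lab06]{Lab} F. Labourie, \textit{Anosov flows, surface groups and curves in projective space}, Invent. Math. 165 (2006), 51--114.

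\bibitem[LO25]{LO} M. Lee and H. Oh, \textit{Properness and finiteness of totally geodesic submanifolds in the convex core}, arXiv:2511.09377.

\bibitem[Mar71]{Mar71} G. A. Margulis, \textit{On the action of unipotent groups in the space of lattices}, Mat. Sb. 86 (1971), 552--556.

\bibitem[Mar89]{Mar89} G. A. Margulis, \textit{Discrete subgroups and ergodic theory}, in Number theory, trace formulas and discrete groups, Academic Press, 1989, 377--398.

\bibitem[MMO17]{MMO} C. McMullen, A. Mohammadi and H. Oh, \textit{Geodesic planes in hyperbolic $3$-manifolds}, Invent. Math. 209 (2017), 425--461.

\bibitem[Mit85]{Mit} J. Mitchell, \textit{On Carnot-Carath\'eodory metrics}, J. Differential Geom. 21 (1985), 35--45.

\bibitem[MS95]{MS} S. Mozes and N. Shah, \textit{On the space of ergodic invariant measures of unipotent flows}, Ergodic Theory Dynam. Systems 15 (1995), 149--159.

\bibitem[PS17]{PS} R. Potrie and A. Sambarino, \textit{Eigenvalues and entropy of a Hitchin representation}, Invent. Math. 209 (2017), 885--925.

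\bibitem[Rat91]{Rat} M. Ratner, \textit{On Raghunathan's measure conjecture}, Ann. of Math. 134 (1991), 545--607.

\bibitem[ZZ19]{ZZ} T. Zhang and A. Zimmer, \textit{Regularity of limit sets of Anosov representations}, arXiv:1903.11021.

\bibitem[Zim17]{Zim} A. Zimmer, \textit{Projective Anosov representations, convex cocompact actions, and rigidity}, arXiv:1704.08582.

\end{thebibliography}

\end{document}
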